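\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}
\newcommand{\bP}{\mathbb P}\newcommand{\bR}{\mathbb R}
\newcommand{\bV}{\mathbb V}\newcommand{\bL}{\mathbb L}
\newcommand{\sF}{\mathscr F}\newcommand{\sG}{\mathscr G}
\newcommand{\dd}{\mathbf d}
\newcommand{\sq}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\dv}{div}
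\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{$L^p$-Theory of Linear Degenerate SPDEs: Maximal Regularity under H\"ormander-Type Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove maximal $L^p$-regularity, $2\le p<\infty$, for linear degenerate stochastic partial differential equations (SPDEs) built from vector fields, with drift and transport noise. The solution gains two derivatives over the deterministic force and one over the stochastic force, in a Sobolev scale defined by Lie brackets, and no moments are lost. The result covers H\"ormander's condition with brackets of the drift and of the noise. It also covers all affine and all periodic real-analytic vector fields, however degenerate. It thus unites Krylov's $L^p$ estimates with those of Rothschild and Stein. The corresponding pathwise estimate is shown to fail almost surely.
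\end{abstract}

\section{Introduction}

Fix $T\in(0,\infty)$ and a $d_1$-dimensional Wiener process $W$ on a complete filtered probability space $(\Omega,\sF,\{\sF_t\}_{t\ge0},\bP)$. We study the following SPDE on $Q=[0,T]\times\bR^d$:
\begin{equation}\label{SPDE}
\left\{\begin{aligned}
du&=\Big[\tfrac12(L_i^2+M_k^2)u+V_0u+cu+f+L_i(b^iu+g^i)+M_k(\beta^ku+h^k)\Big]dt\\
&\quad+\big[M_ku+\beta^ku+h^k\big]dW^k_t,\\
u(0)&=u_0 .
\end{aligned}\right.
\end{equation}
Repeated indices are summed. The vector fields $L_1,\dots,L_{d_0}$, $M_1,\dots,M_{d_1}$ and $V_0$ act as first-order operators and may depend on $(\omega,t)$. The term $\frac12M_k^2u$ is the It\^o correction of the transport noise, so all dissipation comes from the $L_i$. The equation is super-parabolic if the $L_i$ span $\bR^d$ uniformly, and degenerate otherwise.

Two classical theories give sharp $L^p$ estimates for special cases of \eqref{SPDE}. Krylov's theory \cite{Kr96,Kr99} allows noise but requires super-parabolicity. The theory of Rothschild and Stein \cite{RS} allows degeneracy but has no noise. We prove such estimates when both are present. Here is a special case of the main result; $\|\cdot\|_p$ is the norm of $L^p(\bR^d)$.

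\begin{thm}\label{thm-intro}
Let $c,b,\beta,u_0$ vanish, and let the vector fields be independent of $(\omega,t)$. Suppose that one of the following holds.
\begin{itemize}
\item[(a)] The fields are bounded with all their derivatives, and finitely many among the $L_i$ and their iterated brackets with $L$, $M$ and $V_0$ span $\bR^d$ uniformly.
\item[(b)] The fields are periodic and real-analytic.
\item[(c)] The fields are affine.
\end{itemize}
Then for every $p\in[2,\infty)$ the solution of \eqref{SPDE} satisfies
\begin{align*}
E\int_0^T\|L_iu\|_p^p\,dt&\le C\,E\int_0^T\big(\|f\|_p^p+\|g\|_p^p+\|h\|_p^p\big)dt,\\
E\int_0^T\|L_iL_{i'}u\|_p^p\,dt&\le C\,E\int_0^T\|f\|_p^p\,dt\qquad\text{if }g=h=0 .
\end{align*}
\end{thm}

The fields $M_k$ need not be small, and they need not lie in the span of the $L_i$. Theorem \ref{thm-main} gives the full statement. It treats a whole scale of Sobolev spaces, controls the brackets as well, and allows random coefficients that are only measurable in time.

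For degenerate SPDEs, solvability in $L^p$-Sobolev spaces with no gain of derivatives is due to Krylov and Rozovskii \cite{KR} and to Gerencs\'er, Gy\"ongy and Krylov \cite{GGK}. Hypoellipticity was proved by Chaleyat-Maurel and Michel \cite{CM} and by Krylov \cite{Kr16}. Our starting point is the work of Qiu \cite{Qiu}, from which we take the form of the free terms in \eqref{SPDE}. He proved the first estimate of Theorem \ref{thm-intro} for $p=2$, without any bracket condition. He deduced a gain of $2^{-n_0}$ derivatives in $L^2$ when at most $n_0$ successive brackets of the $L_i$ are needed to span $\bR^d$. The sharp estimates with $p>2$ that we know of concern special structures. Kim and Kim \cite{KK} treat coefficients independent of $x$, with the smallest eigenvalue of the diffusion as a weight. Zhang and Zhang \cite{ZZ} obtain optimal estimates in Besov spaces $B^s_{p,\infty}$ for stochastic kinetic equations; see also \cite{PP}. For deterministic equations with drift we refer to \cite{BB,BCLP,BZ}.

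A common way to treat transport noise is to remove it by a stochastic flow and to apply deterministic estimates path by path. This cannot give Theorem \ref{thm-intro}. Already for $L_1=D_1$ and $M_1=x_1D_2$, the best pathwise constant is almost surely infinite (Proposition \ref{prop-counter}). Adaptedness of the data has to be used.

Our proof uses no lifting to nilpotent groups and no kernel estimates. We write the solution as an average over characteristics, as in \cite{KR}, and split it dyadically in frequency and in elapsed time. Each piece is differentiated either by commuting derivatives onto the data or by Malliavin integration by parts. The main difficulty is to sum the pieces in $L^p$ without loss. Along a characteristic, the time averages are controlled by the one-dimensional maximal function, and the unbounded Malliavin weights are removed by Doob's inequality. The remaining orthogonality comes from Littlewood--Paley theory for one vector field at a time.

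The integration by parts follows Kusuoka and Stroock \cite{Ku,KS87}, who introduced finite generation of brackets for this purpose. We use it within the partial Malliavin calculus \cite{KS84}; see \cite{CLL} for related gradient bounds in filtering. Scaled vector fields and their exponentials are used as in \cite{NSW,St}. Function spaces adapted to weighted H\"ormander fields are developed in \cite{St}, and filtrations by modules of vector fields are used in \cite{AMY}.

Section 2 contains the hypotheses and the results. Section 3 develops the Sobolev spaces. Solvability and integration by parts are treated in Section 4, and the main results are proved in Section 5.

\section{Preliminaries and the main results}

We fix $p\in[2,\infty)$ and write $D=(D_1,\dots,D_d)$ for the gradient. For a Banach space $\mathbb B$, let $\cL^p(\mathbb B)$ be the space of predictable processes in $L^p(\Omega\times[0,T];\mathbb B)$. Let $\cS^p(\mathbb B)$ be the space of continuous adapted processes with $E\sup_t\|X_t\|_{\mathbb B}^p<\infty$. By $\cL^\infty(C_b^\infty)$ we mean the predictable functions that are smooth in $x$ and bounded together with each $x$-derivative.

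Put $(V_1,\dots,V_{d_0+d_1})=(L_1,\dots,L_{d_0},M_1,\dots,M_{d_1})$ and $G=(g,h)$. The index $l$ always runs from $1$ to $d_0+d_1$. We also fix smooth vector fields $Y_1,\dots,Y_N$, independent of $(\omega,t)$, with integer weights $w_a\ge1$, and set $\bar w=\max_aw_a$.

Let $\cB$ be the algebra of functions which, together with all their iterated derivatives along $Y_a,V_0,V_l$, belong to $\cL^\infty(C_b^\infty)$. If the fields have coefficients in $\cL^\infty(C_b^\infty)$, then $\cB=\cL^\infty(C_b^\infty)$. Let $\bL_j$ be the set of linear combinations of $\{Y_a:w_a\le j\}$ with coefficients in $\cB$.

\medskip\noindent
$(\cA)$ {\it The fields $Y_a$, $V_0$, $V_l$ and $(V_l\cdot D)V_l$ (no summation) are predictable and smooth in $x$. Their values at $x=0$ and each of their $x$-derivatives of positive order are bounded. The divergences of $Y_a,V_0,V_l$ and the functions $c,b^i,\beta^k$ belong to $\cB$.}

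\medskip\noindent
$(\cH)$ {\it For all indices:
\begin{itemize}
\item[(1)] $[Y_a,Y_b]\in\bL_{w_a+w_b}$;
\item[(2)] $L_i\in\bL_1$, $\ [M_k,Y_a]\in\bL_{w_a+1}$ and $\ [V_0,Y_a]\in\bL_{w_a+2}$;
\item[(3)] $Y_a$ is a $\cB$-linear combination of the fields $L_i$, the fields $Y_b$ and $[V_l,Y_b]$ with $w_b\le w_a-1$, and, if $V_0$ is independent of $(\omega,t)$, the fields $[V_0,Y_b]$ with $w_b\le w_a-2$.
\end{itemize}}

It follows that $[V_l,\bL_j]\subset\bL_{j+1}$ and $[V_0,\bL_j]\subset\bL_{j+2}$. The $Y_a$ are not required to span $\bR^d$.

\begin{rmk}\label{rmk-ex}
(i) Let $V_0,V_l$ be independent of $(\omega,t)$, and either all bounded with their derivatives or all affine. Set $\bV_0=\emptyset$, $\bV_1=\{L_1,\dots,L_{d_0}\}$ and
$$\bV_j=\bV_{j-1}\cup\{[V_l,Y]:Y\in\bV_{j-1},\ l\ge1\}\cup\{[V_0,Y]:Y\in\bV_{j-2}\}.$$
We say that the system is of \emph{finite type} if, for some $\ell$, every element of $\bigcup_j\bV_j$ is a $\cB$-linear combination of elements of $\bV_\ell$. In that case list $\bV_\ell$ as $Y_1,\dots,Y_N$ and put $w_a=\min\{j:Y_a\in\bV_j\}$. Then $(\cH)$ holds, part (1) being a consequence of the Jacobi identity.

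The three cases of Theorem \ref{thm-intro} are of finite type. This is clear in (a). In (b) it holds because the ring of real-analytic functions on a torus is Noetherian \cite{Fr}. In (c) it holds because affine fields form a finite-dimensional Lie algebra.

(ii) A super-parabolic equation with coefficients in $\cL^\infty(C_b^\infty)$ satisfies $(\cH)$ with $Y_a=D_a$ and $w_a=1$.

(iii) Let $V_0=v\cdot D_x$, $L_i=\sigma^{ij}(\omega,t)D_{v_j}$ and $M_k=\theta^{jk}(\omega,t)D_{v_j}$, with $\sigma,\sigma^{-1},\theta$ bounded. This kinetic equation satisfies $(\cH)$ with the $D_{v_j}$ of weight $1$ and the $D_{x_j}$ of weight $3$.
\end{rmk}

Each $Y_a$ generates the group $e^{sY_a}u=u\circ\exp(sY_a)$ on $L^p$. Fix $\lambda\ge1+\max_a\sup|\dv Y_a|$ and put $A_a=\lambda-Y_a$. For $m\ge0$, let $H^{m,p}_Y$ be the intersection of the domains of the fractional powers $A_a^{m/w_a}$, with norm
$$\|u\|_{m,p}=\sum_{a=1}^N\|A_a^{m/w_a}u\|_p .$$
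These spaces decrease as $m$ increases, and $H_Y^{0,p}=L^p$. In Remark \ref{rmk-ex}(ii) they are the Bessel potential spaces $H^m_p=(1-\Delta)^{-m/2}L^p$. In (iii) they measure $m$ derivatives in $v$ and $m/3$ derivatives in $x$. For a word $I=(a_1,\dots,a_n)$, possibly empty, we write
$$Y^I=Y_{a_1}\cdots Y_{a_n},\qquad \#I=n,\qquad |I|=w_{a_1}+\dots+w_{a_n}.$$

\begin{defn}
A solution of \eqref{SPDE} is a process $u\in\cS^p(L^p)$ such that, for each $\phi\in C_c^\infty(\bR^d)$, the time-integrated equation tested against $\phi$ holds almost surely for all $t\in[0,T]$.
\end{defn}

A constant is called \emph{structural} if it depends only on $p,m,T,d_0,d_1,N,\lambda$, the weights, and bounds for finitely many derivatives along $Y_a,V_0,V_l$ of the following functions: the coefficients in $(\cH)$, the divergences in $(\cA)$, and $c,b,\beta$. The Euclidean bounds in $(\cA)$ are used only qualitatively.

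\begin{thm}\label{thm-main}
Assume $(\cA)$ and $(\cH)$, and let $m\ge0$. Let $u_0\in L^p(\Omega,\sF_0;H_Y^{m+1-2/p,p})$, $f\in\cL^p(H_Y^{(m-1)^+,p})$ and $g^i,h^k\in\cL^p(H_Y^{m,p})$.

(i) SPDE \eqref{SPDE} has a unique solution $u$, and with a structural constant $C$,
\begin{equation}\label{est-main}
\begin{split}
&E\sup_{t\le T}\|u(t)\|_p^p+E\int_0^T\|u\|_{m+1,p}^p\,dt\\
&\qquad\le C\Big\{E\|u_0\|_{m+1-2/p,p}^p+E\int_0^T\big(\|f\|^p_{(m-1)^+,p}+\|g\|_{m,p}^p+\|h\|_{m,p}^p\big)dt\Big\}.
\end{split}
\end{equation}

(ii) The same bound holds for $E\int_0^T\|Y^Iu\|_p^p\,dt$ whenever $|I|\le m+1$.

(iii) If $D_1,\dots,D_d\in\bL_\ell$, then $u\in\cL^p(H_p^{(m+1)/\ell})$, with the corresponding bound. Here the constant also depends on the coefficients expressing the $D_i$.
\end{thm}

Theorem \ref{thm-intro} is assertion (ii) for $m=0$ and $m=1$. For $m=1$, assertion (iii) gives the Rothschild--Stein gain of $2/\ell$ derivatives.

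Since \eqref{est-main} loses neither derivatives nor moments, it is stable under perturbations of the leading coefficients. We obtain a version of Krylov's theorem in which vector fields replace the coordinate derivatives.

\begin{cor}\label{cor-cont}
Let $X_0,\dots,X_n$ be independent of $(\omega,t)$ and bounded with all their derivatives. Assume that the system $L_i=X_i$, $M=0$, $V_0=X_0$ is of finite type, and let $Y$ be the associated family. Let $a=a^\top$ and $\theta$ be bounded predictable matrix fields, continuous in $x$ uniformly in $(\omega,t,x)$, with $2a-\theta\theta^\top\ge\kappa\,\mathrm{Id}$ for some $\kappa>0$.

(i) For data as in Theorem \ref{thm-main} with $m=0$, the equation
$$du=\big[X_i(a^{ij}X_ju+g^i)+X_0u+f\big]dt+\big[\theta^{ik}X_iu+h^k\big]dW^k_t,\qquad u(0)=u_0,$$
has a unique solution in $\cS^p(L^p)\cap\cL^p(H_Y^{1,p})$.

(ii) If $\theta\in\cL^\infty(C_b^\infty)$, then for data as in Theorem \ref{thm-main} with $m=1$, the equation
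$$du=\big[a^{ij}X_iX_ju+X_0u+f\big]dt+\big[\theta^{ik}X_iu+h^k\big]dW^k_t,\qquad u(0)=u_0,$$
has a unique solution in $\cS^p(L^p)\cap\cL^p(H_Y^{2,p})$.

In both cases \eqref{est-main} holds with a constant independent of the data.
\end{cor}

The next proposition marks two limits of the theory.

\begin{prop}\label{prop-counter}
Let $d=2$, and let $V_0,c,b,\beta,u_0,h$ vanish.

(i) Let $L_1=D_1$, $M_1=x_1D_2$ and $g=0$. For almost every path of $W$, the pathwise solution map $f\mapsto L_1^2u$ is unbounded on $L^2(Q)$.

(ii) Let $T=2$, $M=0$, $f=0$, $L_1=D_1$ and $L_2=(1_{t\le1}\sin x_1+1_{t>1})D_2$. For every $p>2$, the map $g\mapsto L_2u$ is unbounded on $L^p(Q)$.
\end{prop}

\begin{rmk}
The fields in (ii) satisfy the H\"ormander condition of \cite{Qiu}, which is imposed at each time separately. That condition therefore does not suffice for $p>2$. This is why $(\cH)$ refers to a weighted family $Y$ that does not depend on time.
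\end{rmk}

\begin{rmk}[Scaling]\label{rmk-scale}
For $0<r\le1$, the fields $rV_l$, $r^2V_0$, $r^{w_a}Y_a$ satisfy $(\cH)$ with each coefficient multiplied by a nonnegative power of $r$. Structural constants for the rescaled systems are therefore uniform in $r$.
\end{rmk}

\section{Sobolev spaces associated with vector fields}

This section uses only $(\cA)$ and $(\cH)$(1). Freezing $(\omega,t)$, we have $[Y_b,Y_a]=\gamma_{ba}^eY_e$ with functions $\gamma^e_{ba}$ of $x$ alone, which vanish if $w_e>w_a+w_b$. For integers $j\ge0$ put
$$Y_{a,j}=2^{-jw_a}Y_a,\quad Y_j^I=2^{-j|I|}Y^I,\quad A_{a,j}=2^{-jw_a}A_a,\quad \sq{u_j}=\Big\|\Big(\sum_{j}|u_j|^2\Big)^{1/2}\Big\|_p .$$
When the index $a=0$ is explicitly allowed, $Y_{0,j}$ is the identity operator.

\subsection{Square functions along one vector field}

For each $a$,
\begin{equation}\label{FS}
\sq{\textstyle\int_{-1}^1e^{sY_{a,j}}|u_j|\,ds}\le C\sq{u_j}.
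\end{equation}
Indeed, the maximal operator on the line is bounded on $L^p(\bR;\ell^2)$ \cite{FS}. Apply this to $s\mapsto1_{|s|\le2}u_j(\exp(sY_a)x)$, integrate in $x$, and use that the operators $e^{sY_a}$, $|s|\le2$, are uniformly bounded on $L^p$.

If $-A$ generates a semigroup of positive contractions on $L^p$ and $A$ is invertible, then $A$ has a bounded $H^\infty$-calculus on every sector of half-angle greater than $\pi/2$; see \cite[Section 10.7]{HNVW}. This applies to $A_a$ and to $1-\Delta$. Let $q>1$ and $\psi_{\alpha,n}(z)=z^\alpha(1+z)^{-n}$ with $0<\alpha<n$. The finite sums $\sum_j\pm\psi_{\alpha,n}(q^{-j}A)$ are then uniformly bounded. Khintchine's inequality and duality give
\begin{equation}\label{LP}
\sq{\psi_{\alpha,n}(q^{-j}A)u}\le C\|u\|_p,\qquad
\Big\|\sum_j\psi_{\alpha,n}(q^{-j}A)u_j\Big\|_p\le C\sq{u_j}.
\end{equation}

\begin{lem}\label{lem-syn}
Let $\mu>0$ and let $n>\mu$ be an integer. Then
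$$\Big\|\sum_ju_j\Big\|_{\mu,p}\le C\sum_{\#I\le n}\sq{2^{j\mu}Y_j^Iu_j}.$$
\end{lem}

\begin{proof}
With $\alpha=\mu/w_a$ we have $A_a^\alpha u_j=\psi_{\alpha,n}(A_{a,j})(1+A_{a,j})^n2^{j\mu}u_j$. Expand the power and use the second inequality in \eqref{LP}.
\end{proof}

\subsection{A dyadic decomposition}

For $s\in\bR^N$ put $\cE_j(s)=e^{s_1Y_{1,j}}\cdots e^{s_NY_{N,j}}$. Thus $\cE_j(s)=\cE_0(\delta_js)$, where $\delta_js=(2^{-jw_a}s_a)_a$. Let $\cC$ be the algebra of sequences of smooth functions $\kappa_j(s,x)$, $|s|_\infty<\delta$, such that each iterated derivative in $s$ and along the fields $2^jY_{a,j}$ is bounded uniformly in $j,s,x$. The number $\delta\le1$ is chosen below.

We claim that there are matrices $\mathsf P,\mathsf Q$ with $\mathsf P^{\pm1},\mathsf Q^{\pm1}\in\cC$ such that
\begin{equation}\label{PQ}
\cE_j(s)Y_{a,j}=\mathsf P_{ab}Y_{b,j}\cE_j(s),\qquad \partial_{s_a}\cE_j(s)=\mathsf Q_{ab}\cE_j(s)Y_{b,j}.
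\end{equation}
To see this, fix $b$. The matrix $\gamma^{(j)}=(2^{-j(w_a+w_b-w_e)}\gamma_{ba}^e)_{a,e}$ belongs to $\cC$. Differentiation in $s$ shows that
$$e^{sY_{b,j}}Y_{a,j}e^{-sY_{b,j}}=\rho_{ae}Y_{e,j},\qquad\text{where}\quad\partial_s\rho=(e^{sY_{b,j}}\gamma^{(j)})\rho,\quad\rho(0)=\mathrm{Id}.$$
Hence $Y_{a,j}e^{sY_{b,j}}=(\rho^{-1})_{ae}e^{sY_{b,j}}Y_{e,j}$. A derivative of order $k$ of $e^{sY_{b,j}}\gamma^{(j)}$ along the fields therefore involves only derivatives of $\rho^{-1}$ of order less than $k$. By induction and Gronwall's inequality, $\rho^{\pm1}\in\cC$, and $e^{sY_{b,j}}$ preserves $\cC$. Moving a field across the factors of $\cE_j(s)$ one at a time gives \eqref{PQ}, with $\mathsf P^{\pm1},\mathsf Q\in\cC$ and $\mathsf Q=\mathrm{Id}$ at $s=0$. For small $\delta$ we also have $\mathsf Q^{-1}\in\cC$. This proves the claim.

By uniqueness for the equation for $\rho$, the construction respects scaling:
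\begin{equation}\label{cov}
\mathsf Q^{(j)}_{ab}(s,x)=2^{-j(w_a-w_b)}\mathsf Q^{(0)}_{ab}(\delta_js,x).
\end{equation}

Let $\cK$ be the set of sequences of operators
$$K_ju(x)=\int\kappa_j(s,x)\,(\cE_j(s)u)(x)\,ds,$$
where $\kappa\in\cC$ vanishes for $s$ outside a compact subset of $(-\delta,\delta)^N$. Below, $K_j$ denotes a member of $\cK$ that may change at each occurrence. Identities between operators are checked on $C_c^\infty$ and extended by continuity.

\begin{lem}\label{lem-K}
(i) $\sq{K_ju_j}\le C\sq{u_j}$.

(ii) The sequences $K_jY_{a,j}$ and $Y_{a,j}K_j$ belong to $\cK$, and $K_jY_{a,j}=\sum_bY_{b,j}K_j+2^{-j}K_j$.

(iii) $\sq{K_jY_{a,j}u}\le C\|u\|_p$.
\end{lem}

\begin{proof}
Assertion (i) follows from $N$ applications of \eqref{FS}. By \eqref{PQ} and integration by parts in $s$,
\begin{align*}
K_jY_{a,j}&=-\int\partial_{s_b}\big(\kappa(\mathsf Q^{-1})_{ab}\big)\cE_j\,ds
=Y_{b,j}\int\kappa\mathsf P_{ab}\cE_j\,ds-\int Y_{b,j}(\kappa\mathsf P_{ab})\cE_j\,ds,\\
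Y_{a,j}K_j&=\int(Y_{a,j}\kappa)\cE_j\,ds+\int\kappa(\mathsf P^{-1})_{ab}\cE_jY_{b,j}\,ds .
\end{align*}
Since $2^jY_{b,j}$ preserves $\cC$, this proves (ii). Finally,
$$K_jY_{a,j}u=K_j(1+A_{a,j})^2\,\psi_{1,2}(A_{a,j})\,Y_aA_a^{-1}u .$$
Now (iii) follows from (i), (ii) and \eqref{LP}.
\end{proof}

\begin{prop}\label{prop-dec}
Let $n>\bar w$ be an integer. There are operators $(\Delta_j)\in\cK$ with $\sum_j\Delta_ju=u$ in $L^p$ for all $u\in L^p$, such that for each $\mu\in[0,n)$,
\begin{equation}\label{dec1}
\sum_{\#I\le n}\sq{2^{j\mu}Y_j^I\Delta_ju}\le C\|u\|_{\mu,p}.
\end{equation}
Moreover, for each such $\mu$ and each integer $j_*$, there are bounded operators $T_{j,a}$ on $L^p$, each a finite sum of members of sequences in $\cK$, such that
\begin{equation}\label{dec2}
\sum_{j<i\le j_*}\Delta_i=\sum_{a=0}^NY_{a,j}T_{j,a},\qquad\sum_{a=0}^N\sq{2^{j\mu}T_{j,a}u}\le C\|u\|_{\mu,p}.
\end{equation}
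The constant does not depend on $j_*$.
\end{prop}

\begin{proof}
Choose $\varphi\in C_c^\infty(-2^{-\bar w}\delta,2^{-\bar w}\delta)$ with integral $1$ and with vanishing moments of orders $1,\dots,n-1$. Write $\chi[Y]=\int\chi(s)e^{sY}ds$, and set
$$\Pi_j=\varphi[Y_{1,j}]\cdots\varphi[Y_{N,j}],\qquad\Delta_0=\Pi_0,\qquad\Delta_j=\Pi_j-\Pi_{j-1}.$$
Then $\Pi_j\to\mathrm{Id}$ strongly. For $j\ge1$, a change of variables gives $\Delta_j=\int\kappa(s)\cE_j(s)ds$. Here $\kappa\in C_c^\infty((-\delta,\delta)^N)$ is independent of $j$, and all its moments of order less than $n$ vanish. Hence $\kappa=\sum_{|\nu|=n}\partial^\nu\kappa_\nu$ with $\kappa_\nu\in C_c^\infty((-\delta,\delta)^N)$.

Iterating \eqref{PQ} and using \eqref{cov}, we find for $|\nu|=n$ that
$$\partial_s^\nu\cE_j=\sum_{1\le\#I\le n}c^{(j)}_{\nu,I}\,\cE_jY_j^I,\qquad c_{\nu,I}\in\cC,\qquad
c^{(j)}_{\nu,I}(s,x)=2^{-j(w\cdot\nu-|I|)}c^{(0)}_{\nu,I}(\delta_js,x).$$
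We use the last formula when $|I|<n$, noting that $w\cdot\nu\ge n$. Integration by parts gives
\begin{equation}\label{cancel}
\Delta_j=\sum_{1\le\#I\le n}2^{-j(n-|I|)^+}K_jY_j^I,\qquad j\ge1 .
\end{equation}
By Lemma \ref{lem-K}(ii), each $Y_j^{I'}\Delta_j$ has the same form.

\emph{The case $\mu=0$.} Estimate \eqref{dec1} follows from \eqref{cancel} and Lemma \ref{lem-K}. Since $n>\bar w$, the terms of \eqref{cancel} with $\#I=1$ have the form $2^{-j}K_j$. The other terms have the form $K_jY_{a,j}Y_{b,j}$. By Lemma \ref{lem-K}(ii) and (iii),
$$\Delta_j=\sum_{a=1}^NY_{a,j}S_{j,a}+2^{-j}K_j,\qquad\sq{S_{j,a}u}\le C\|u\|_p,$$
with $(S_{j,a})_j\in\cK$. So \eqref{dec2} holds with $T_{j,a}=\sum_{j<i\le j_*}2^{-(i-j)w_a}S_{i,a}$ for $a\ge1$ and $T_{j,0}=\sum_{j<i\le j_*}2^{-i}K_i$.

\emph{The case $\mu>0$.} By Taylor's formula, $1-\varphi[Y_{a,j}]=\chi_k[Y_{a,j}]Y_{a,j}^k$ for $1\le k\le n$, with $\chi_k$ bounded and supported in $[-1,1]$. Therefore
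$$B_j:=(1-\varphi[Y_{a,j}])(1+A_{a,j}^{-1})^n=1-\varphi[Y_{a,j}]+\sum_{k=1}^n\binom nk\chi_k[Y_{a,j}](Y_aA_a^{-1})^k .$$
The bounded operator $Y_aA_a^{-1}$ does not depend on $j$, so \eqref{FS} gives $\sq{B_ju_j}\le C\sq{u_j}$. With $\alpha=\mu/w_a$,
$$2^{j\mu}(1-\varphi[Y_{a,j}])u=B_j\,\psi_{n-\alpha,n}(A_{a,j})A_a^\alpha u .$$
Also $1-\Pi_j=\sum_a\varphi[Y_{1,j}]\cdots\varphi[Y_{a-1,j}](1-\varphi[Y_{a,j}])$. From \eqref{FS} and \eqref{LP} we obtain
\begin{equation}\label{Jackson}
\sq{2^{j\mu}(1-\Pi_j)u}\le C\|u\|_{\mu,p}.
\end{equation}

Let $\Sigma$ be the left side of \eqref{dec1} with $j$ restricted to $j\le j_*$. It is finite. Fix an integer $k_0\ge1$. The terms with $j<k_0$ contribute at most $C(k_0)\|u\|_p$. For $j\ge k_0$ write
$$\Delta_ju=\Delta_j(1-\Pi_{j-k_0})u+\sum_{k=k_0}^j\Delta_j\Delta_{j-k}u .$$
In \eqref{cancel}, the operator $2^{-j(n-|I|)^+}Y_j^I$ equals $Y^I_{j-k}$ times a factor at most $2^{-nk}$. Lemma \ref{lem-K} and \eqref{Jackson} give
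$$\Sigma\le C(k_0)\|u\|_{\mu,p}+C\,\Sigma\sum_{k\ge k_0}2^{-(n-\mu)k},$$
where the last $C$ is independent of $k_0$ and $j_*$. Take $k_0$ large and let $j_*\to\infty$ to obtain \eqref{dec1}. Then \eqref{dec2} holds with $T_{j,0}=\sum_{j<i\le j_*}\Delta_i$ and $T_{j,a}=0$ for $a\ge1$, because $\sum_{k\ge1}2^{-k\mu}<\infty$.
\end{proof}

\begin{cor}\label{cor-emb}
Let $m\ge0$. Multiplication by an element of $\cB$ is bounded on $H_Y^{m,p}$, and $\|Y^Iu\|_{m,p}\le C\|u\|_{m+|I|,p}$. If $D_1,\dots,D_d\in\bL_\ell$, then $H_Y^{m,p}$ embeds continuously in $H_p^{m/\ell}$.
\end{cor}

\begin{proof}
Let $m>0$, and write $u=\sum_j\Delta_ju$ with $n$ large. The first two assertions follow from \eqref{dec1} and Lemma \ref{lem-syn}. Under the last hypothesis, $2^{-j\ell|\nu|}D^\nu$ is a combination of the $Y_j^I$, $\#I\le|\nu|$, with bounded coefficients. The proof of Lemma \ref{lem-syn} then applies with $A=1-\Delta$, $q=4^\ell$ and $\alpha=m/(2\ell)$.

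For $m=0$ only the second assertion needs proof. It follows from the case $m>0$ and the bound $\|Y_av\|_p\le C\|v\|_{w_a,p}$.
\end{proof}

\section{Solvability and integration by parts}

In this section $c,b,\beta$ vanish. The data $\dd=(u_0,f,G)$ are called \emph{regular} if they are smooth in $x$, have bounded derivatives of each order, and vanish outside a fixed compact set. Regular data are dense in $L^p$, and the operators of Proposition \ref{prop-dec} preserve them.

\subsection{Characteristics and solvability in $L^p$}

Let $B$ be a $d_0$-dimensional Wiener process on a second probability space, with expectation $E'$. On the product space, write $\tilde\bP$ for the probability, $\tilde E=EE'$, $\sG_t$ for the product filtration, and $Z=(B,W)$. By $(\cA)$, the It\^o equation
$$d\Phi=-V_l(t,\Phi)\,dZ^l_t+\big(\tfrac12(V_l\cdot D)V_l-V_0\big)(t,\Phi)\,dt$$
generates a flow $\Phi_{s,t}$ of smooth diffeomorphisms \cite[Chapter 4]{Kun}. Put $\Phi_t=\Phi_{0,t}$ and $J_t=\det D\Phi_t$. Then
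\begin{equation}\label{Jac}
dJ_t=J_t\Big[-\dv V_l\,dZ^l_t+\big(\tfrac12\dv(V_l\dv V_l)-\dv V_0\big)dt\Big],
\end{equation}
with coefficients evaluated at $(t,\Phi_t)$. By the It\^o--Wentzell formula, a spatially smooth random field $U$ satisfies
\begin{equation}\label{ext}
dU=\big[\tfrac12V_l^2U+V_0U+f+V_lG^l\big]dt+\big[V_lU+G^l\big]dZ^l_t
\end{equation}
if and only if
\begin{equation}\label{char}
d[U(t,\Phi_t(y))]=f(t,\Phi_t(y))\,dt+G^l(t,\Phi_t(y))\,dZ^l_t\quad\text{for all }y.
\end{equation}
We call $(f,G)$ the free terms of \eqref{ext}. For regular data, put $\Xi_t[\dd]=0$ for $t<0$ and
$$\Xi_t[\dd](y)=u_0(y)+\int_0^tf(s,\Phi_s(y))\,ds+\int_0^tG^l(s,\Phi_s(y))\,dZ_s^l,\qquad t\ge0.$$

For a random field $F$, let $\widehat F(t,y)=J_t(y)^{1/p}F(t,\Phi_t(y))$. Then $\|\widehat F(t)\|_p=\|F(t)\|_p$. By \eqref{Jac} and \eqref{char},
\begin{equation}\label{hat}
d\widehat U=\big(\widehat f+\varrho_l\widehat G^l+\varrho_0\widehat U\big)dt+\big(\widehat G^l+\varrho_l\widehat U\big)dZ^l_t,
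\end{equation}
where $\varrho_0,\varrho_l$ are bounded by structural constants.

We shall use the following commutation rule three times. Let $P$ be a differential operator or a mollifier, independent of $(\omega,t)$. For any vector field $V$,
$$PV^2=V^2P+2V[P,V]+[[P,V],V].$$
Hence, if $U$ solves \eqref{ext} or \eqref{SPDE}, then $PU$ solves the same equation with free terms
\begin{equation}\label{comm}
Pf+[P,V_l]G^l+\big(\tfrac12[[P,V_l],V_l]+[P,V_0]\big)U\quad\text{and}\quad PG^l+[P,V_l]U .
\end{equation}

\begin{prop}\label{prop-exist}
Assume $(\cA)$. For $u_0\in L^p(\Omega,\sF_0;L^p)$ and $f,G^l\in\cL^p(L^p)$, SPDE \eqref{SPDE} has a unique solution, and for $t\le T$,
\begin{equation}\label{basic}
E\sup_{s\le t}\|u(s)\|_p^p\le C\Big\{E\|u_0\|_p^p+E\int_0^t\big(\|f\|_p^p+\|G\|_p^p\big)ds\Big\}.
\end{equation}
For regular data, $u(t)=E'\big[\Xi_t[\dd]\circ\Phi_t^{-1}\big]$.
\end{prop}

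\begin{proof}
For regular data, $U(t)=\Xi_t[\dd]\circ\Phi_t^{-1}$ is smooth, has compact support almost surely, and solves \eqref{ext}. Apply the Burkholder--Davis--Gundy (BDG) and Gronwall inequalities to \eqref{hat}, and integrate in $y$. This gives \eqref{basic} for $U$, with $\tilde E$ in place of $E$. Applying $E'$ to the weak form of \eqref{ext} removes the integrals against $B$. So $u=E'U$ is a solution and satisfies \eqref{basic}. Existence for general data follows by density.

For uniqueness we use a double commutator argument, as in \cite{PS}. Let $u$ be a solution with zero data, and let $P_\eps$ be convolution with a standard mollifier $\rho_\eps$. Commutation with a field $V$ acts on integral kernels as $-(V_x+V_y+\dv V(y))$. The fields $V_0$, $V_l$ and $(V_l\cdot D)V_l$ are Lipschitz. Hence the kernels of $[P_\eps,V_0]$, $[P_\eps,V_l]$ and $[[P_\eps,V_l],V_l]$ are bounded by $C\eps^{-d}1_{|x-y|\le\eps}$. These operators tend to zero on $C_c^\infty$, and therefore strongly on $L^p$. By \eqref{comm}, $v=P_\eps u$ solves \eqref{SPDE} with free terms $f_\eps,G_\eps$ that tend to zero in $\cL^p(L^p)$.

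Apply It\^o's formula to $|v(t,x)|^p$, and integrate against a cutoff $\zeta=\zeta_1(x/R)$. By $(\cA)$, the functions $V_0^*\zeta$, $V_l^*\zeta$ and $(V_l^*)^2\zeta$ are bounded uniformly in $R\ge1$. For $V=V_l$ and $G=G^l_\eps$,
\begin{align*}
\int\zeta p|v|^{p-2}v\,V(\tfrac12Vv+G)&=\frac{p(p-1)}2\int\zeta|v|^{p-2}\big(G^2-|Vv+G|^2\big)\\
&\quad+\int\big(\tfrac12|v|^p(V^*)^2\zeta+p|v|^{p-2}vG\,V^*\zeta\big).
\end{align*}
The term containing $|Vv+G|^2$ cancels the It\^o correction if $V=M_k$, and is nonpositive if $V=L_i$. Take expectations, let $R\to\infty$, and use the inequalities of Young and Gronwall. We get
$$E\|P_\eps u(t)\|_p^p\le CE\int_0^T(\|f_\eps\|_p^p+\|G_\eps\|_p^p)\,ds\to0 .$$
Thus $u=0$.
\end{proof}

\subsection{Conditional integration by parts}

Assume $(\cA)$ and $(\cH)$. Let $0<r\le1$ and $0\le s<t=s+r^2\le T$. Given matrices $\alpha^0,\alpha^l$ with entries in $\cB$, let $S(z)$ be an entry of the value at time $t$ of the solution of
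\begin{equation}\label{eqS}
d\mathsf S=r^{-1}\alpha^l(\tau,\Phi_{s,\tau}(z))\,\mathsf S\,dZ^l_\tau+r^{-2}\alpha^0(\tau,\Phi_{s,\tau}(z))\,\mathsf S\,d\tau,\qquad\mathsf S_s=\mathrm{Id}.
\end{equation}

\begin{prop}\label{prop-ibp}
For each word $I$ there is a $\sG_t$-measurable random field $\Theta$ such that
$$r^{|I|}Y^IE'\big[(S\psi)\circ\Phi_{s,t}^{-1}\big]=E'\big[(\Theta\psi)\circ\Phi_{s,t}^{-1}\big]$$
for all $\sG_s$-measurable random fields $\psi$ with $\tilde E\|\psi\|_p^p<\infty$, and
$$\tilde E\big[|\Theta(z)|^q\,\big|\,\sG_s\big]\le C_q\quad\text{a.s., for all }z\in\bR^d,\ q<\infty .$$
The constant $C_q$ depends only on $q$, $I$, structural bounds, and bounds for finitely many derivatives of the $\alpha$'s along the fields. In particular, it does not depend on $r,s,z$.
\end{prop}

\begin{proof}
By Brownian scaling and Remark \ref{rmk-scale}, we may take $r=1$ and $[s,t]=[0,1]$. The weights constructed below depend only on $\omega$ and on the increments of $B$ over this interval. Their bounds use only that $Z$ is a Wiener process there. This stays true after conditioning on any event of $\sF_s$ of positive probability. It is therefore enough to prove unconditional bounds. Fix $z$, and omit it from the notation.

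\emph{Step 1: Malliavin derivatives.} For a vector field $X$ put $\Phi_\tau^*X=(D\Phi_\tau)^{-1}X(\tau,\Phi_\tau)$. If $X$ is independent of $(\omega,t)$, It\^o's formula gives
\begin{equation}\label{pull}
d\,\Phi_\tau^*X=-\Phi_\tau^*[V_l,X]\,dZ_\tau^l+\Phi_\tau^*\big(\tfrac12[V_l,[V_l,X]]-[V_0,X]\big)d\tau .
\end{equation}
For $X=Y_a$, expand the brackets in terms of the $Y_b$. Uniqueness for linear equations gives $\Phi_\tau^*Y_a=(R_\tau)_{ab}Y_b(z)$, where $R$ solves an equation of the form \eqref{eqS}. Write $L_i=\sigma_{ia}Y_a$ with $\sigma_{ia}\in\cB$. Then
$$\Phi_\tau^*L_i=\eta^i_{\tau,b}Y_b(z),\qquad \eta^i_{\tau,b}=\sigma_{ia}(\tau,\Phi_\tau)(R_\tau)_{ab}.$$

Let $\cD$ be the Malliavin derivative with respect to $B$ alone. The coefficients do not depend on $B$. Hence $\cD^i_\tau\Phi_{\tau'}=-D\Phi_{\tau'}\,\Phi_\tau^*L_i$ for $\tau\le\tau'$, and for $\phi\in\cB$ or $\phi\in C_c^\infty$,
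\begin{equation}\label{mall}
\cD_\tau^i[\phi(\Phi_{\tau'})]=-\eta_\tau^i\cdot R_{\tau'}^{-1}(Y\phi)(\Phi_{\tau'}),\qquad Y\phi=(Y_a\phi)_a .
\end{equation}

Call a random variable or process \emph{admissible} if it and all its $\cD$-derivatives have moments of every order, uniformly in time, with bounds of the kind stated in the proposition. Then $R^{\pm1}$, $J^{\pm1}$, $\mathsf S$ and $\phi(\tau,\Phi_\tau)$, $\phi\in\cB$, are admissible. Indeed, the bounds of order zero hold because the linear equations have bounded coefficients. Given the bounds of order $k-1$, formula \eqref{mall} gives those of order $k$ for every $\phi(\tau,\Phi_\tau)$. Differentiating the linear equations $k$ times and using the BDG and Gronwall inequalities gives them for $R^{\pm1},J^{\pm1},\mathsf S$.

\emph{Step 2: nondegeneracy.} Put
$$\Gamma=\sum_i\int_0^1\eta_\tau^i\otimes\eta_\tau^i\,d\tau,\qquad\mathsf E=\{(\xi\cdot Y_b(z))_b:\xi\in\bR^d\}\subset\bR^N .$$
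We show that, for unit vectors $e\in\mathsf E$, all $k$ and all $\eps\in(0,1)$,
\begin{equation}\label{nondeg}
\tilde\bP(e\cdot\Gamma e\le\eps)\le C_k\eps^k .
\end{equation}
The argument is a variant of that of Norris \cite{No}, in the style of \cite{Ha}.

Write $e=(\xi\cdot Y_b(z))_b$, and put $\widetilde X_\tau=\xi\cdot\Phi_\tau^*X$ for $X\in\bL_{\bar w}$. Since $\widetilde Y_a=(Re)_a$, the variable $\sup_\tau|\widetilde X_\tau|$ has all moments. Also $e\cdot\Gamma e=\sum_i\int_0^1|\widetilde L_i|^2d\tau$.

Call $F\ge0$ \emph{small} if, for some $\nu>0$ and all $k$,
$$\tilde\bP(e\cdot\Gamma e\le\eps,\ F>\eps^\nu)\le C_k\eps^k,\qquad\eps\in(0,1).$$
Smallness is preserved by sums, by positive powers, and by multiplication with variables that have all moments. By the exponential martingale inequality, a continuous martingale that starts at zero and has small quadratic variation has small supremum.

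Let $X\in\bL_{\bar w}$ be independent of $(\omega,t)$. By \eqref{pull}, $d\widetilde X=\mathsf b\,d\tau+\mathsf s\cdot dZ$, where $\sup|\mathsf b|$ and $\sup|\mathsf s|$ have all moments. We need two facts.
\begin{itemize}
\item[(a)] If $\sup|\widetilde X|$ is small, then so are $\int_0^1|\mathsf s|^2$ and $\sup_\tau|\int_0^\tau\mathsf b|$. Indeed,
$$\int_0^1|\mathsf s|^2d\tau=\widetilde X_1^2-\widetilde X_0^2-2\int_0^1\widetilde X\mathsf b\,d\tau-2\int_0^1\widetilde X\mathsf s\cdot dZ,$$
and each term on the right has small absolute value. So the martingale part of $\widetilde X$ is small, and hence so is its drift part.
\item[(b)] If $F=\sup_\tau|\int_0^\tau\widetilde X|$ is small, then so is $\sup|\widetilde X|$. Indeed, the $\frac14$-H\"older seminorm $[\widetilde X]$ has all moments, and $\sup|\widetilde X|\le2F/\vartheta+\vartheta^{1/4}[\widetilde X]$ for $0<\vartheta\le\frac12$.
\end{itemize}

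We prove by induction on $j\ge1$ that $\sup|\widetilde Y_a|$ is small when $w_a=j$. Suppose this is known for all weights less than $j$. By (a), the process $[V_l,Y_b]^\sim$ is small in $L^2(0,1)$ when $w_b\le j-1$.

If $w_b\le j-2$, then $[V_l,Y_b]\in\bL_{j-1}$. So $[V_l,[V_l,Y_b]]$ is a $\cB$-linear combination of fields $Y_{b'}$ and $[V_l,Y_{b'}]$ with $w_{b'}\le j-1$, and the corresponding process is small in $L^2(0,1)$. By (a) and \eqref{pull}, the primitive of $[V_0,Y_b]^\sim$ has small supremum. If $V_0$ is independent of $(\omega,t)$, then $\sup|[V_0,Y_b]^\sim|$ is small by (b).

The $\widetilde L_i$ are small in $L^2(0,1)$ by definition. Now $(\cH)$(3) shows that $\int_0^1|\widetilde Y_a|$ is small when $w_a=j$, and (b) completes the induction. Thus the constant $1=\sum_a|\widetilde Y_a(0)|^2$ is small, which is \eqref{nondeg}.

\emph{Step 3: integration by parts.} Let $\pi$ be the orthogonal projection onto $\mathsf E$, and put $\Gamma'=\pi\Gamma\pi+\mathrm{Id}-\pi$. This matrix is admissible. By \eqref{nondeg} and the usual covering of the unit sphere \cite[Lemma 2.3.1]{Nu}, its inverse has all moments. So the inverse is admissible too.

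Let $\phi\in C_c^\infty$. The vector $R_1^{-1}(Y\phi)(\Phi_1)=\big(Y_b(\phi\circ\Phi_1)(z)\big)_b$ lies in $\mathsf E$. Hence \eqref{mall} gives
$$(Y\phi)(\Phi_1)=-R_1(\Gamma')^{-1}\pi\sum_i\int_0^1\eta_\tau^i\,\cD_\tau^i[\phi(\Phi_1)]\,d\tau .$$
By Meyer's inequalities \cite[Section 1.5]{Nu}, applied for fixed $\omega$, the adjoint of $\cD$ maps admissible processes to admissible variables. So for each admissible $F$ and each $a$ there is an admissible $F'$, independent of $\phi$, with
$$E'[F\,(Y_a\phi)(\Phi_1)]=E'[F'\phi(\Phi_1)].$$
Since $Y_a^*=-Y_a-\dv Y_a$, iteration gives an admissible $F_I(z)$ such that
$$E'\big[SJ_1\,((Y^I)^*\phi)(\Phi_1)\big]=E'\big[F_I\,\phi(\Phi_1)\big].$$
The construction is measurable in $z$. The factor $\psi(z)$ may be inserted on both sides, because it does not depend on the increments of $B$ that are differentiated. Integrate in $z$ and substitute $x=\Phi_1(z)$. This proves the proposition with $\Theta=F_I/J_1$.
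\end{proof}

\section{$L^p$ estimates for the derivatives of solutions}

\subsection{Summation over the scales}

A linear change of time preserves $(\cA)$ and $(\cH)$, so we assume $T<1$ in the proof of Theorem \ref{thm-main}. For $t\in[0,T]$ put $t_j=t-4^{-j}$. The index $j$ runs over $0,\dots,j_*$, and no constant depends on $j_*$.

\begin{lem}\label{lem-scales}
Let $v_j\ge0$ be $\sF_0$-measurable random fields and $F_j\ge0$ predictable random fields. For each $t$ and $j$, let $\tau_j\in[t_j^+,t]$ be nonrandom, and let $U_j$ be a vector-valued smooth random field on $[t_j^+,\tau_j]$; both depend measurably on $t$. Suppose that $U_j$ solves \eqref{ext} componentwise, with free terms $(f,G)$ satisfying
$$|G|+2^{-j}|f|\le\Lambda\big(2^j|U_j|+F_j\big),\qquad\text{and that}\quad|U_j(t_j^+)|\le1_{t<4^{-j}}\,v_j .$$
Then, with $C$ depending also on $\Lambda$,
$$\int_0^T\tilde E\,\sq{2^j\widehat U_j(\tau_j)}^p\,dt\le C\Big\{E\,\sq{2^{j(1-2/p)}v_j}^p+E\int_0^T\sq{F_j(s)}^p\,ds\Big\}.$$
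\end{lem}

\begin{proof}
Fix $t$ and $y$. For $s\in[t_j^+,\tau_j]$ put $\xi_j(s)=e^{-\vartheta4^j(s-t_j^+)}\widehat U_j(s,y)$, with $\vartheta$ to be chosen. Extend $\xi_j$ to $[0,t]$ continuously by constants. The extension is adapted, since $\xi_j(t_j^+)=0$ unless $t_j^+=0$. Let $1_j$ be the indicator of $[t_j^+,\tau_j]$, and set
$$H=\sum_j|\xi_j|^2,\qquad H_1=\int_0^t\sum_j1_j4^j|\xi_j|^2ds,\qquad H_2=\int_0^t\sum_j1_j\widehat F_j^2\,ds .$$
By \eqref{hat}, It\^o's formula and Young's inequality, for large $\vartheta$,
$$\sup H+(2\vartheta-C)H_1\le2H(0)+CH_2+2\sup|\mathcal M|,$$
where $\mathcal M$ is a local martingale with $\langle\mathcal M\rangle_t\le C(H_1+H_2)\sup H$. The constants do not depend on $\vartheta$. After localization, the BDG inequality gives, in the norm of $L^{p/2}(\tilde\bP)$,
$$\|\sup|\mathcal M|\|\le\tfrac18\|\sup H\|+C\|H_1\|+C\|H_2\| .$$
For $\vartheta$ large, the terms $\sup H$ and $H_1$ can be absorbed on the left. Since $|\xi_j(t)|\ge e^{-\vartheta}|\widehat U_j(\tau_j,y)|$, we obtain
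\begin{equation*}
\tilde E\Big(\sum_j|\widehat U_j(\tau_j,y)|^2\Big)^{p/2}\le C\tilde E\Big(\sum_j1_{t<4^{-j}}v_j(y)^2+\sum_j\int_{t_j^+}^t\widehat F_j(s,y)^2ds\Big)^{p/2}.
\end{equation*}

Apply this with $U_j,v_j,F_j$ multiplied by $2^j$, and integrate in $t$. By Minkowski's inequality,
$$\Big\|\sum_j4^j1_{t<4^{-j}}v_j^2\Big\|_{L^{p/2}(dt)}\le\sum_j4^{j(1-2/p)}v_j^2 .$$
Next, let $\chi\ge0$ belong to $L^{(p/2)'}(0,T)$, and let $\chi^*$ be its Hardy--Littlewood maximal function. Then
$$\int_0^T\chi(t)\sum_j4^j\int_{t_j^+}^t\widehat F_j^2\,ds\,dt\le2\int_0^T\chi^*\sum_j\widehat F_j^2\,ds\le C\|\chi\|_{L^{(p/2)'}}\Big\|\sum_j\widehat F_j^2\Big\|_{L^{p/2}(ds)} .$$
It remains to integrate in $y$ and to use $\sq{\widehat F_j(s)}=\sq{F_j(s)}$.
\end{proof}

The next lemma, a variant of Stein's martingale inequality, removes the Malliavin weights without any loss of moments.

\begin{lem}\label{lem-doob}
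Let $(\sG^j)$ be an increasing sequence of $\sigma$-fields, and let $\xi_j$ be $\sG^j$-measurable. Suppose that $\tilde E[|\Theta_j|^q\,|\,\sG^j]\le C_q$ for all $j$ and all $q<\infty$. Then
$$\tilde E\Big(\sum_j|\Theta_j\xi_j|^2\Big)^{p/2}\le C\,\tilde E\Big(\sum_j|\xi_j|^2\Big)^{p/2}.$$
\end{lem}

\begin{proof}
For $p=2$, condition each term on $\sG^j$. For $p>2$, take $\chi\ge0$ of norm one in $L^{(p/2)'}$, and fix $1<\rho<(p/2)'$. The conditional H\"older inequality gives
$$\tilde E\Big[\chi\sum_j|\Theta_j\xi_j|^2\Big]\le C\,\tilde E\Big[\sup_j\big(\tilde E[\chi^\rho\,|\,\sG^j]\big)^{1/\rho}\sum_j|\xi_j|^2\Big].$$
By Doob's inequality, the supremum has bounded norm in $L^{(p/2)'}$.
\end{proof}

\subsection{Proof of the main theorem}

For a sequence of data $\dd_j=(v_j,f_j,G_j)$ put
$$\mathcal N(\dd_j)=E\,\sq{2^{j(m+1-2/p)}v_j}^p+E\int_0^T\Big(\sq{2^{j(m-1)}f_j}^p+\sq{2^{jm}G_j}^p\Big)dt .$$
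Operators act on data componentwise. Fix an integer $n>\max(m+1,\bar w)$.

\begin{prop}\label{prop-key}
Let $c,b,\beta$ vanish. Let $\dd_j$ and $\dd_{j,a}$ be regular data such that
$$\sum_{j<i\le j_*}\dd_i=\sum_{a=0}^NY_{a,j}\dd_{j,a},\qquad0\le j\le j_* .$$
Then the solution $u$ with data $\sum_j\dd_j$ satisfies
\begin{equation}\label{key}
E\int_0^T\|u\|_{m+1,p}^p\,dt\le C\Big\{\sum_{\#I\le n}\mathcal N(Y_j^I\dd_j)+\sum_{a=0}^N\mathcal N(\dd_{j,a})\Big\}.
\end{equation}
\end{prop}

\begin{proof}
Since $t_0<0$, we have
$$\Xi_t[\dd_i]=(\Xi_t-\Xi_{t_i})[\dd_i]+\sum_{j<i}(\Xi_{t_{j+1}}-\Xi_{t_j})[\dd_i].$$
Sum over $i$ and use Proposition \ref{prop-exist}. This gives $u(t)=\sum_j(u_j'(t)+u_j''(t))$, where
$$u_j'(t)=E'\big[(\Xi_t-\Xi_{t_j})[\dd_j]\circ\Phi_t^{-1}\big],\qquad
u_j''(t)=E'\Big[(\Xi_{t_{j+1}}-\Xi_{t_j})\Big[\sum_{a=0}^NY_{a,j}\dd_{j,a}\Big]\circ\Phi_t^{-1}\Big].$$
By Lemma \ref{lem-syn}, it is enough to bound $E\int_0^T\sq{2^{j(m+1)}Y_j^Iu_j'}^pdt$, and the same expression for $u_j''$, when $\#I\le n$.

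\emph{Step 1: the terms $u_j'$.} We have $u_j'(t)=E'U_j(t)$. Here $U_j$ solves \eqref{ext} on $[t_j^+,t]$ with free terms $(f_j,G_j)$ and initial value $1_{t<4^{-j}}v_j$.

By $(\cH)$ and the Leibniz rule, $[Y^I,V_l]$ is a $\cB$-linear combination of operators $Y^{I'}$ with $\#I'\le\#I$ and $|I'|\le|I|+1$. The same holds for $[[Y^I,V_l],V_l]$ and $[Y^I,V_0]$, with $|I'|\le|I|+2$. By \eqref{comm}, the vector $(2^{jm}Y_j^IU_j)_{\#I\le n}$ satisfies the hypothesis of Lemma \ref{lem-scales}, with $\tau_j=t$ and
$$F_j=2^{jm}\sum_{\#I\le n}\big(|Y_j^IG_j|+2^{-j}|Y_j^If_j|\big).$$
That lemma, together with the inequalities of Minkowski and Jensen for $E'$, gives
$$E\int_0^T\sq{2^{j(m+1)}Y_j^Iu_j'}^p\,dt\le C\sum_{\#I'\le n}\mathcal N(Y_j^{I'}\dd_j).$$

\emph{Step 2: moving the derivatives out of the data in $u_j''$.} If $t_{j+1}<0$, then $u_j''(t)=0$, and we discard this $j$. By $(\cH)$, there are matrices $\alpha^0,\alpha^l$, with indices in $\{0,\dots,N\}$, such that for $0\le b\le N$ and smooth $\phi$,
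\begin{align*}
[Y_{b,j},V_l]\phi&=2^j\sum_{a=0}^NY_{a,j}(\alpha^l_{ab}\phi),\\
\big(\tfrac12[[Y_{b,j},V_l],V_l]+[Y_{b,j},V_0]\big)\phi&=4^j\sum_{a=0}^NY_{a,j}(\alpha^0_{ab}\phi).
\end{align*}
Their entries lie in $\cB$, with bounds uniform in $j$. The terms with $a=0$ arise from moving the coefficients inside the derivatives.

Write $\dd_{j,a}=(v_{j,a},f_{j,a},G_{j,a})$. Let $\mathbf U_j=(U_{j,a})_{0\le a\le N}$ solve \eqref{ext} on $[t_j^+,t]$, with initial values $1_{t<4^{-j}}v_{j,a}$ and free terms
\begin{align*}
\mathbf G^l_a&=1_{s\le t_{j+1}}G^l_{j,a}-2^j\alpha^l_{ab}U_{j,b},\\
\mathbf f_a&=1_{s\le t_{j+1}}f_{j,a}-2^j\alpha^l_{ab}\mathbf G^l_b-4^j\alpha^0_{ab}U_{j,b}.
\end{align*}
By \eqref{char}, this is a linear stochastic differential system along each characteristic, so it has a smooth solution.

By \eqref{comm}, the field $\sum_{a=0}^NY_{a,j}U_{j,a}$ solves \eqref{ext} with free terms $1_{s\le t_{j+1}}\sum_{a=0}^NY_{a,j}(f_{j,a},G_{j,a})$. Hence \eqref{char} gives
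$$u_j''(t)=\sum_{a=0}^NY_{a,j}E'U_{j,a}(t).$$
Lemma \ref{lem-scales}, applied to $2^{jm}\mathbf U_j$ with $\tau_j=t_{j+1}$, gives
\begin{equation}\label{far}
\int_0^T\tilde E\,\sq{2^{j(m+1)}\widehat{\mathbf U}_j(t_{j+1})}^p\,dt\le C\sum_{a=0}^N\mathcal N(\dd_{j,a}).
\end{equation}

\emph{Step 3: smoothing on $[t_{j+1},t]$.} Put $s=t_{j+1}$. On $[s,t]$ the system is homogeneous. Thus $\mathbf U_j(t)=(\mathsf S_t\mathbf U_j(s))\circ\Phi_{s,t}^{-1}$, where $\mathsf S$ solves an equation of the form \eqref{eqS} with $r=2^{-j-1}$. Proposition \ref{prop-ibp}, applied to the operators $Y^I_jY_{a,j}$, gives a vector of weights $\Theta_j$ such that
$$Y_j^Iu_j''(t)=E'\big[(\Theta_j\cdot\mathbf U_j(t_{j+1}))\circ\Phi_{t_{j+1},t}^{-1}\big].$$
Move $E'$ outside the norm, and make the substitution $x=\Phi_t(y)$, which is the same for all $j$. We obtain
$$E\,\sq{2^{j(m+1)}Y_j^Iu_j''(t)}^p\le\int_{\bR^d}\tilde E\Big(\sum_j\big|\Theta_j'(y)\big|^2\,\big|2^{j(m+1)}\widehat{\mathbf U}_j(t_{j+1},y)\big|^2\Big)^{p/2}dy,$$
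where $\Theta_j'=(J_t/J_{t_{j+1}})^{1/p}\,\Theta_j\circ\Phi_{t_{j+1}}$.

The point $\Phi_{t_{j+1}}(y)$ and the vector $\widehat{\mathbf U}_j(t_{j+1},y)$ are $\sG_{t_{j+1}}$-measurable. By Proposition \ref{prop-ibp} and \eqref{Jac}, for almost every $y$, all conditional moments of $\Theta_j'(y)$ given $\sG_{t_{j+1}}$ are bounded by constants. These $\sigma$-fields increase with $j$. So Lemma \ref{lem-doob} removes the factors $\Theta_j'$. Integration in $t$ and \eqref{far} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Suppose first that $c,b,\beta$ vanish. Use Proposition \ref{prop-dec} with $\mu=m+1-2/p$ for $u_0$, with $\mu=(m-1)^+$ for $f$, and with $\mu=m$ for $G$. Put $\dd_j=\Delta_j\dd$ and $\dd_{j,a}=T_{j,a}\dd$ for $j\le j_*$.

If $\dd$ is regular, then \eqref{key} holds for the solution with data $\sum_{j\le j_*}\Delta_j\dd$. For fixed $j_*$, the right side of \eqref{key} is continuous in the $L^p$ norms of $\dd$, by Lemma \ref{lem-K}. The left side is lower semicontinuous in these norms, by \eqref{basic}, the closedness of fractional powers and the reflexivity of $L^p$. So this inequality holds for all data in $L^p$.

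By \eqref{dec1} and \eqref{dec2}, its right side is bounded by the right side of \eqref{est-main}, uniformly in $j_*$. Letting $j_*\to\infty$ and adding \eqref{basic} proves \eqref{est-main}.

For general $c,b,\beta$, regard $(f+cu,\,g+bu,\,h+\beta u)$ as the free terms. Estimate \eqref{basic}, Picard iteration and Gronwall's inequality give a unique solution, which satisfies \eqref{basic}. Suppose that $u\in\cL^p(H_Y^{\mu,p})$ for some $0\le\mu\le m$. By Corollary \ref{cor-emb}, the case already proved applies with $\mu$ in place of $m$. Thus $u\in\cL^p(H_Y^{\mu+1,p})$, with the corresponding bound. Starting from $\mu=0$, we reach (i) in finitely many steps. Assertions (ii) and (iii) follow from Corollary \ref{cor-emb}.
\end{proof}

\subsection{Continuous coefficients and counterexamples}

\begin{proof}[Proof of Corollary \ref{cor-cont}]
Suppose first that $a,\theta\in\cL^\infty(C_b^\infty)$. Put
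$$\sigma=(2a-\theta\theta^\top)^{1/2},\qquad L_i=\sigma^{ij}X_j,\qquad M_k=\theta^{jk}X_j,\qquad V_0=X_0 .$$
Since $\sigma^{\pm1}\in\cB$, condition $(\cH)$ holds with the same family $Y$. The second-order operators in (i) and (ii) differ from $\frac12(L_i^2+M_k^2)$ by $\cB$-linear combinations of $X_1,\dots,X_n$. Any term $\phi X_jv$ with $\phi\in\cB$ and $j\ge1$ has the form $L_i(\phi^iv)+\phi^0v$ with $\phi^i,\phi^0\in\cB$. After adding and subtracting $M_kh^k$, both equations take the form \eqref{SPDE}, and Theorem \ref{thm-main} applies.

In general, mollify in $x$ to get smooth $a_\eps,\theta_\eps$ that converge uniformly to $a,\theta$. In (ii) keep $\theta_\eps=\theta$. For small $\eps$ the parabolicity constant is at least $\kappa/2$.

Consider the smooth equation on a time interval of length at most $r^2$, with zero initial value, and rescale it as in Remark \ref{rmk-scale}. For $r=r(\eps)$ small, the finitely many derivatives of $a_\eps,\theta_\eps$ of positive order along the rescaled fields that enter a structural constant are at most $1$. Theorem \ref{thm-main} therefore gives, in the $\cL^p(L^p)$ norm on this interval,
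$$\|X_iu\|\le C_0\|(g,h)\|\ \text{ in (i) if }f=0,\qquad\|X_iX_ju\|\le C_0\|f\|\ \text{ in (ii) if }h=0 .$$
The powers of $r$ cancel, and $C_0$ is independent of $\eps$.

In (i), let $\mathcal T$ map $(g,h)$ to $\big((a-a_\eps)^{ij}X_ju,\,(\theta-\theta_\eps)^{ik}X_iu\big)$. In (ii), let it map $f$ to $(a-a_\eps)^{ij}X_iX_ju$. Here $u$ solves the smooth equation with the other data equal to zero. Then $\mathcal T$ is bounded on $\cL^p(L^p)$. It is block triangular with respect to a partition of $[0,T]$ into intervals of length at most $r^2$. For small $\eps$ its diagonal blocks have norm at most $\frac12$. Hence $\mathrm{Id}-\mathcal T$ is invertible, which gives existence, uniqueness and the estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-counter}]
(i) The pathwise solution is $u(t,x)=v(t,x_1,x_2+x_1W_t)$, where
$$\partial_tv=\tfrac12(D_1+W_tD_2)^2v+f(t,x_1,x_2-x_1W_t).$$
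For a continuous function $w$ on an interval $\mathcal I$, consider the operators
$$F\mapsto q(t)\int_{\inf\mathcal I}^te^{-\int_s^tq}F(s)\,ds,\qquad q=\tfrac12(\xi_1+\xi_2w)^2,\quad\xi\in\bR^2 .$$
Let $\mathsf N_{\mathcal I}(w)$ be the supremum of their norms on $L^2(\mathcal I)$. By Plancherel's theorem, the map $f\mapsto\frac12L_1^2u$ has norm $\mathsf N_{[0,T]}(W)$. The functional $\mathsf N_{\mathcal I}$ is lower semicontinuous in the uniform norm and increases with $\mathcal I$. It is unchanged by increasing affine changes of $t$ and of $w$.

On $[0,1]$ take $w=\delta^{-1}(t-1+\delta)^+$, $\xi=(0,\delta^{-1/2})$ and $F=1$, with $0<\delta<\frac12$. Then $\int_0^1q=\frac16$ and $\int_0^1q^2=(20\delta)^{-1}$, so $\mathsf N_{[0,1]}(w)\ge c_0\delta^{-1/2}$ with $c_0>0$. Wiener measure has full support. Hence $\bP(\mathsf N_{[0,1]}(W)>R)>0$ for every $R$.

For infinitely many disjoint intervals $\mathcal I\subset[0,T]$, the variables $\mathsf N_{\mathcal I}(W)$ are independent copies of $\mathsf N_{[0,1]}(W)$. It follows that $\mathsf N_{[0,T]}(W)=\infty$ almost surely.

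(ii) Take $0\ne\psi\in C_c^\infty(\bR^2)$ and put $\phi=D_1D_2\psi$. Let $\chi$ be smooth, with $\chi(0)=1$ and $\chi=0$ on $(-\infty,-1]$. For small $r$, write $\phi_r(x)=\phi(x_1/r,x_2/r^2)$. For $t\le1$ put
$$u=\chi\Big(\frac{t-1}{r^2}\Big)\phi_r,\qquad g^1=\frac1r\chi'\Big(\frac{t-1}{r^2}\Big)(D_2\psi)_r-\frac12L_1u,\qquad g^2=-\frac12L_2u .$$
For $t>1$ put $g=0$, and continue $u$ by the heat equation. Then $u$ is the solution of \eqref{SPDE}.

The function $g$ is bounded by $C/r$ and is supported in a set of measure at most $Cr^5$. So $\|g\|^p_{L^p(Q)}\le Cr^{5-p}$. On the other hand,
$$u(1+r^4\tau)=\big(e^{\tau(r^2D_1^2+D_2^2)/2}\phi\big)_r ,$$
and $D_2e^{\tau(r^2D_1^2+D_2^2)/2}\phi$ has a nonzero limit in $L^p([0,1]\times\bR^2)$ as $r\to0$. Therefore $\|L_2u\|^p_{L^p(Q)}\ge c_0r^{7-2p}$ for small $r$. The ratio of the two quantities is at least a constant times $r^{2-p}$, which is unbounded for $p>2$.
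\end{proof}

\end{document}
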